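\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cM{{\mathcal M}}
\def\eps{\varepsilon}
\def\bk{{\mathbf k}}
\def\bp{{\mathbf p}}
\def\bu{{\mathbf u}}
\def\bv{{\mathbf v}}
\def\bw{{\mathbf w}}
\def\by{{\mathbf y}}
\def\bz{{\mathbf z}}

\begin{document}
\title[The Duffin--Schaeffer Problem on Manifolds]
{The Duffin--Schaeffer Problem on Nondegenerate Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cM\subset\R^n$ be a smooth nondegenerate manifold, let $\beta\in\R^n$, and let $\psi:\N\to[0,1/2]$. For monotonic $\psi$, it is known that almost every $\by\in\cM$ satisfies $\|q\by-\beta\|<\psi(q)$ infinitely often when $\sum\psi(q)^n$ diverges. Removing monotonicity is the Duffin--Schaeffer problem for manifolds. We solve it for every nondegenerate manifold of dimension at least $n/2+2$, with no curvature assumption. Moreover, the number of solutions $q\le X$ is almost everywhere asymptotic to $\sum_{q\le X}(2\psi(q))^n$. This covers all nondegenerate hypersurfaces in $\R^n$ for $n\ge6$. It also covers cylinders over the moment curve that have far more rational points near them than the volume heuristic predicts. In arbitrary codimension, the same conclusion holds if the second fundamental form has rank at least four in every normal direction.
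\end{abstract}
\maketitle

\section{Introduction}
Let $\cM\subset\R^n$ be a $C^\infty$ submanifold of dimension $d$ and codimension $m=n-d\ge1$. It is \emph{nondegenerate} if, at almost every point, the partial derivatives of positive order of a local parametrization span $\R^n$. Fix $\beta\in\R^n$ and any function $\psi:\N\to[0,1/2]$, and put
\begin{equation}\label{def count}
R(\by,X):=\#\{1\le q\le X:\|q\by-\beta\|<\psi(q)\},
\qquad \Psi(X):=\sum_{q\le X}\psi(q)^n .
\end{equation}
Here $\|\cdot\|$ is the distance to the nearest integer point in the supremum norm $|\cdot|$.\footnote{We write $A_1\lesssim A_2$ or $A_1=O(A_2)$ if $|A_1|\le CA_2$, and $A_1\asymp A_2$ if the bound holds in both directions. The constant $C$ may depend on $\cM$ and on the auxiliary objects $B,\eps,G,\Phi,\lambda$ fixed below, but not on $\psi$. We write $e(t)=e^{2\pi it}$, and $|E|$ for the Lebesgue measure of a set $E$.}

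The mean of $R(\cdot,X)$ over the torus is $2^n\Psi(X)$. For $n\ge2$ and $\beta=0$, Gallagher \cite{Gal} proved that $R(\by,X)\to\infty$ for almost all $\by\in\R^n$ whenever $\Psi(X)\to\infty$, whatever the function $\psi$. On nondegenerate manifolds the same statement is known for \emph{monotonic} $\psi$, by Beresnevich \cite{Ber} and Beresnevich--Datta \cite{BD1}. The convergence counterpart is due to Beresnevich--Yang \cite{BY}.

Huang \cite[\S1]{Hua} asked whether, for $\beta=0$ and arbitrary $\psi$, almost every point of $\cM$ has infinitely many solutions under the stronger hypothesis $\sum(\varphi(q)\psi(q)/q)^n=\infty$, where $\varphi$ is Euler's function. He called this the Duffin--Schaeffer conjecture for manifolds and recorded that there was no progress on it in the literature. We prove a sharper statement for all nondegenerate manifolds of large enough dimension.

\begin{theorem}\label{thm main}
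Let $\cM\subset\R^n$ be a nondegenerate $C^\infty$ manifold of dimension $d\ge n/2+2$. Let $\beta\in\R^n$ and $\psi:\N\to[0,1/2]$ be arbitrary. Then for almost every $\by\in\cM$, as $X\to\infty$,
\begin{equation}\label{eq main}
\begin{cases}
R(\by,X)\text{ stays bounded}, &\text{if }\ \sum_q\psi(q)^n<\infty,\\[2pt]
R(\by,X)\sim 2^n\Psi(X), &\text{if }\ \sum_q\psi(q)^n=\infty.
\end{cases}
\end{equation}
\end{theorem}

The condition on the dimension is the same as $d\ge m+4$. Given enough curvature, it can be dropped, and the proof becomes much shorter.

\begin{theorem}\label{thm curved}
The conclusion \eqref{eq main} also holds for every $C^\infty$ manifold whose second fundamental form, at almost every point, has rank at least $4$ in every nonzero normal direction.
\end{theorem}

Symmetric $d\times d$ matrices of rank at most $3$ form a cone of codimension $\binom{d-2}{2}$. So a generic second fundamental form meets this hypothesis when $m\le\binom{d-2}{2}$.

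The closest earlier result is that of Dodson, Rynne and Vickers \cite{DRV2}, who obtained an asymptotic formula for decreasing $\psi$ under curvature conditions. Without monotonicity, the published results known to us concern convergence. They cover manifolds satisfying curvature or rank conditions \cite{DRV1,BVVZ,Sim} and the parabola \cite{Hua}. The divergence half of \eqref{eq main} is the main point of this paper.

A general $\psi$ may be supported on a sparse set, so one cannot average over the denominator. This ties the problem to counting rational points of fixed denominator near $\cM$. For curves, recent progress on that count is in \cite{CST2}. Divergence needs more than such a count, because one must also control the overlap between two different denominators.

\begin{remark}\label{rem cylinder}
Theorem \ref{thm main} applies where the counting heuristic is false. Let $\cM$ be the product of the moment curve in $\R^{m+1}$ with $[0,1]^{m+3}$, so that $n=2m+4$, and let $m\ge7$. Apply the counterexamples of Chen, Srivastava and Technau \cite{CST1} (see also \cite{GGO}) at distance $\delta=Q^{-1/n}$. They show that for $\beta=0$ and $\psi(q)=q^{-1/n}$, the mean of $R(\cdot,X)$ over $\cM$ exceeds $\Psi(X)$ by a power of $X$. The moments therefore have to be taken over a suitable subset of $\cM$.
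\end{remark}

\begin{remark}
Theorems \ref{thm main} and \ref{thm curved} do not cover curves, surfaces or threefolds, and we leave Huang's question open for them. As in his formulation, we impose no coprimality condition on the solutions.
\end{remark}

\subsection*{\it Sources of the method}
The passage from a variance bound to \eqref{eq main} is classical \cite{Spr}. Sorting linear forms by the size of their gradient and integrating over small cubes comes from Bernik, Kleinbock and Margulis \cite{BKM}. Discarding an exceptional set by quantitative nondivergence follows \cite{BY}, and combining this with integration by parts follows \cite{SST}. Lemma \ref{le generic} is an estimate of the same kind as those in \cite{BKM,BD2}. The new ingredient is Lemma \ref{le pairs}.

\section{A Variance Estimate}
\subsection{A Heuristic}\label{subsec heur}
Until \S\ref{subsec curved} we assume $n\ge2m+4$. In particular $d\ge5$ and $n\ge6$. Up to a null set, $\cM$ is covered by countably many graphs. After permuting coordinates, each has the form
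$$
\by(x)=(x,f(x)),\qquad x\in B,
$$
where $B\subset\R^d$ is a closed cube and the derivatives of $\by$ span $\R^n$ at every point of a slightly larger closed cube. All points $x$ below lie in that larger cube. For $\xi\in\R^n$ put $P_\xi(x):=\xi\cdot\by(x)$. We split $\bk\in\Z^n$ as $(\bu,\bv)\in\Z^d\times\Z^m$ and call $\bv$ its \emph{normal part}. Thus
\begin{equation}\label{eq gradient}
\nabla P_\bk=\bu+\nabla(\bv\cdot f).
\end{equation}

Let $\Phi:\R^n\to\R$ be continuous, with $|\Phi(y)|\lesssim\prod_i(1+|y_i|)^{-2}$ and $\widehat\Phi$ compactly supported. For finitely supported $\psi$, write $\Psi=\sum_q\psi(q)^n$ and
$$
F(x):=\sum_{q:\,\psi(q)>0}\ \sum_{\bp\in\Z^n}\Phi\Big(\frac{q\by(x)-\beta-\bp}{\psi(q)}\Big).
$$
Poisson summation gives
\begin{equation}\label{eq poisson}
F-\widehat\Phi(0)\Psi=\sum_{\bk\ne0}g_\bk(P_\bk),\qquad
g_\bk(\theta):=e(-\bk\cdot\beta)\sum_q\psi(q)^n\,\widehat\Phi(\psi(q)\bk)\,e(q\theta).
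\end{equation}

The rest of this subsection is motivation only. Suppose that $\psi=1/H$ on its support. Then \eqref{eq poisson} has about $H^n$ terms, each of mean square about $H^{-n}\Psi$. Two terms interact only where $\nabla P_{\bk'}\approx t\nabla P_\bk$ for some $t$, and we can afford fewer than $H^n$ interacting pairs.

Approximate $t$ by a fraction $b/a$ with $a\le H$. Then $a\bk'-b\bk$ has bounded gradient, so by \eqref{eq gradient} it is essentially determined by its normal part. This leaves about $H^{2m+2}$ linearly independent pairs at a typical point. The list changes when $x$ moves by $H^{-2}$. On so small a cube, the mean square of a term may be $H$ times its usual size. The total is $H^{2m+3}$, which is less than $H^n$.

\subsection{A generic set, from existing work}\label{subsec generic}
By nondegeneracy and compactness, at each point some derivative of $\nabla P_\xi$ of bounded order has size $\gtrsim|\xi|$. The sublevel set form of van der Corput's lemma therefore gives $\sigma\in(0,1]$ such that
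\begin{equation}\label{eq sublevel}
|\{x:|\nabla P_\xi(x)|\le\delta|\xi|\}|\lesssim\delta^\sigma
\qquad(\xi\ne0,\ \delta>0).
\end{equation}
Fix $\eps>0$, small in terms of $n$ and $\sigma$.

We use the following case of a theorem of Kleinbock and Margulis \cite[Theorem 5.2 and Proposition 3.2]{KM}. Let $h:\R^d\to\mathrm{GL}_n(\R)$ have polynomial entries of degree at most $E$, and let $B_0$ be a ball. Suppose that $\sup_{B_0}|h(x)w|\ge1$ for every exterior product $w$ of linearly independent integer vectors. Then for $0<\delta\le1/n$,
\begin{equation}\label{eq KM}
|\{x\in B_0:|h(x)\bk|<\delta\text{ for some }\bk\in\Z^n\setminus\{0\}\}|\le C\delta^\alpha|B_0|,
\end{equation}
where $C,\alpha>0$ depend only on $d,n,E$.

\begin{lemma}\label{le generic}
For almost every $x\in B$ there is $c>0$ such that
\begin{equation}\label{eq generic}
|\nabla P_\bk(x)|\ge c|\bk|^{-m-\eps},\qquad
\|a\bu\cdot x\|\ge c\,a^{-1-\eps}|\bu|^{-d-\eps}
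\end{equation}
for all nonzero $\bk\in\Z^n$, all nonzero $\bu\in\Z^d$ and all $a\in\N$.
\end{lemma}

\begin{proof}
The second inequality follows from the Borel--Cantelli lemma. For the first, \eqref{eq sublevel} shows that almost everywhere no $\nabla P_\bk$ vanishes. By Borel--Cantelli it then suffices to show, for large dyadic $U$, that the set of $x\in B$ with
\begin{equation}\label{eq bad}
|\nabla P_\bk(x)|\le U^{-m-\eps}\quad\text{for some }0<|\bk|\le U
\end{equation}
has measure bounded by a negative power of $U$.

Let $W(x)$ be the unipotent matrix that sends $\xi=(\bu,\bv)\in\R^n$ to $(\nabla P_\xi(x),\bv)$. Let $w\ne0$ be a decomposable real multivector. Call a coordinate of $W(x)w$ \emph{tangential} if its index set meets $\{1,\dots,d\}$.

We claim that the tangential coordinates cannot all vanish to infinite order at a point $x_0$. Suppose they do. Since $W(x_0)w\ne0$, some non-tangential coordinate $w_I$ is nonzero, and it does not depend on $x$. Take $\xi\ne0$ in the subspace represented by $w$. For $i\le d$, the coordinate $\{i\}\cup I$ of the identity $W\xi\wedge Ww=0$ shows that $w_I\,\partial_iP_\xi$ vanishes to infinite order at $x_0$. This contradicts nondegeneracy. By compactness there is $l\ge1$ such that, for every $x_0\in B$ and every $w$, some tangential coordinate has a derivative of order at most $l$ and of size $\gtrsim|w|$ at $x_0$.

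Cover $B$ by boundedly overlapping balls $B_0$ of radius $r=U^{-\eps/(4l)}$, centered in $B$. On each ball, replace $W$ by its Taylor polynomial $\widetilde W$ at the center. Choose the degree $E\ge l$, depending on $\eps$ but not on $U$, so that $|W-\widetilde W|\lesssim U^{-m-2}$ on $B_0$. Put
$$
h:=U^{-\eps/(2n)}\,\mathrm{diag}(U^{m+\eps}I_d,\,U^{-1}I_m)\,\widetilde W .
$$
The scalar and diagonal factors multiply every tangential coordinate by at least $U^{\eps/2}$. Hence $\sup_{B_0}|h(x)w|\gtrsim U^{\eps/2}r^l=U^{\eps/4}$ for every nonzero decomposable integer $w$. If \eqref{eq bad} holds at $x\in B_0$, then $|h(x)\bk|\le2U^{-\eps/(2n)}$. Now apply \eqref{eq KM} and sum over the balls.
\end{proof}

Fix $c>0$, and let $G\subset B$ be the compact set on which \eqref{eq generic} holds with this constant. Almost every point of $B$ lies in one of countably many such sets. We record three simple estimates.

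\begin{lemma}\label{le tools}
Let $L,Y\ge1$, $0<\gamma\lesssim1$, $\omega>0$, $a\in\N$ and $\theta\in\R$.
\begin{enumerate}
\item[(i)] If $x\in G$, then $O(L^{m+\eps}\gamma)$ nonzero $\bw\in\Z^n$ satisfy $|\bw|\le L$ and $|\nabla P_\bw(x)|\le\gamma$.
\item[(ii)] If $x\in G$, then $O(1+a^{1+\eps}Y^{d+\eps}\omega)$ vectors $\bu\in\Z^d$ satisfy $|\bu|\le Y$ and $\|a\bu\cdot x-\theta\|\le\omega$.
\item[(iii)] Let $K$ be a cube of side $s$, and let $x_0$ lie within $O(s)$ of $K$. Suppose that $|\nabla P_\bk|\asymp\Gamma$ somewhere on $K$ and that $s|\bk|/\Gamma$ is less than a small constant. Then for $1$-periodic $g\ge0$,
$$
\int_Kg(P_\bk)\lesssim\frac{|K|}{s\Gamma}\int_{|\theta-P_\bk(x_0)|\lesssim s\Gamma}g(\theta)\,d\theta
\lesssim|K|\Big(1+\frac1{s\Gamma}\Big)\int_0^1g .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq gradient} there are $O(L^m)$ such vectors, so we may assume that $\gamma$ is small. Put $L_0=(c/2\gamma)^{1/(m+\eps)}$. By \eqref{eq generic}, two of the vectors differ by at least $L_0$, and none exists unless $L\ge L_0$. By \eqref{eq gradient}, their normal parts are $\gtrsim L_0$ apart. So their number is $O((L/L_0)^m)=O(L^{m+\eps}\gamma)$.

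(ii) The values $a\bu\cdot x$ are $\gtrsim a^{-1-\eps}Y^{-d-\eps}$ apart modulo $1$.

(iii) One partial derivative of $P_\bk$ has size $\asymp\Gamma$ throughout $K$. Change variables in that coordinate.
\end{proof}

The next lemma says that, on average over $\bk$, the values of $P_\bk$ near $G$ have bounded density modulo $1$.

\begin{lemma}\label{le density}
Let $V\ge1$ and $\rho>0$, with $V^{m+2}\rho$ sufficiently small. Let $G^\rho$ be the $O(\rho)$-neighborhood of $G$. If the functions $h_\bk\ge0$ are $1$-periodic with $\int_0^1h_\bk\le1$, then
$$
\sum_{0<|\bk|\le V}\int_{G^\rho}h_\bk(P_\bk)\lesssim V^n .
$$
\end{lemma}

\begin{proof}
On $G^\rho$ we have $V^{-m-\eps}\lesssim|\nabla P_\bk|\lesssim V$. Fix a dyadic $\Gamma$ in this range and consider the points where $|\nabla P_\bk|\asymp\Gamma$. Cover $G^\rho$ by a grid of cubes $K$ whose side $s$ is a small multiple of $\Gamma/V$. Since $s\gtrsim\rho$, each cube has a point $x_0\in G$ within $O(s)$. Every $\bk$ that occurs on $K$ satisfies $|\nabla P_\bk(x_0)|\lesssim\Gamma$.

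There are $O(V^m\Gamma^d)$ such $\bk$ if $\Gamma\ge1$, by \eqref{eq gradient}. There are $O(V^{m+\eps}\Gamma)$ if $\Gamma<1$, by Lemma \ref{le tools}(i). Each contributes $O(|K|(1+V/\Gamma^2))$, by Lemma \ref{le tools}(iii). The total is therefore
$$
\lesssim\sum_{1\le\Gamma\lesssim V}\big(V^m\Gamma^d+V^{m+1}\Gamma^{d-2}\big)
+\sum_{V^{-m-\eps}\lesssim\Gamma<1}\frac{V^{m+1+\eps}}{\Gamma}
\lesssim V^n+V^{2m+1+2\eps}\lesssim V^n.\qedhere
$$
\end{proof}

\subsection{Making the Heuristic Rigorous}\label{subsec rigorous}
Fix $\lambda>1$. Call $\psi$ \emph{admissible} if it is finitely supported and each nonzero value $\psi(q)$ has the form $\lambda^{-j}$, $j\ge0$, and is at least $q^{-1/n-\eps}$. Our aim is to find $\eta\in(0,1)$ such that, uniformly over admissible $\psi$,
\begin{equation}\label{eq variance}
\int_G\big|F-\widehat\Phi(0)\Psi\big|^2\lesssim(1+\Psi)^{2-\eta}.
\end{equation}
A bounded range of $q$ contributes $O(1)$ to $F$ and to $\Psi$. So we assume that $\psi$ is supported on large $q$.

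For dyadic $Q$, put
$$
T=T_Q:=Q^{1/n+\eps},\qquad \rho=\rho_Q:=(QT)^{-1/2},\qquad \kappa=\kappa_Q:=Q^\eps T\rho .
$$
We write $A_1\lessapprox A_2$ for $A_1\lesssim Q^{C\eps}A_2$, where $C$ depends only on $n$. Since $n\ge2m+4$ and $\eps$ is small,
\begin{equation}\label{eq scales}
T^{m+2}\rho\le Q^{-1/(3n)},\qquad T\kappa\le Q^{-1/5},\qquad T\kappa\lessapprox T^{-m-1/2}.
\end{equation}

Let $g_{Q,\bk}$ be the part of $g_\bk$ with $Q/2<q\le Q$. For a power $H\ge1$ of $\lambda$, set
$$
A_{Q,H}:=\{Q/2<q\le Q:\psi(q)=1/H\},\qquad
S_{Q,H}(\theta):=\sum_{q\in A_{Q,H}}e(q\theta),
$$
and $\mu_{Q,H}:=H^{-n}\#A_{Q,H}$. Only $H\le T$ occur, and $\sum_{Q,H}\mu_{Q,H}=\Psi$. Moreover
\begin{equation}\label{eq g}
g_{Q,\bk}=\sum_Hc_{H,\bk}H^{-n}S_{Q,H},
\end{equation}
where $c_{H,\bk}=O(1)$, and $c_{H,\bk}=0$ unless $|\bk|\lesssim H$.

Take a grid of cubes $J$ of side $\rho_Q$. Let $\chi_J\ge0$ be a partition of unity with $\chi_J$ supported in $2J$ and $|\partial^\alpha\chi_J|\lesssim_\alpha\rho_Q^{-|\alpha|}$. Let $\chi_{Q,\bk}$ be the sum of those $\chi_J$ for which $2J$ contains a point of $G$ where $|\nabla P_\bk|\ge Q^{-\eps}$. For $|\bk|\lesssim T$, this function is supported where $\operatorname{dist}(x,G)\lesssim\rho_Q$ and $|\nabla P_\bk|\ge Q^{-\eps}/2$. Define
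$$
F_{Q,\bk}:=\chi_{Q,\bk}\,g_{Q,\bk}(P_\bk),\qquad F^*:=\sum_Q\sum_{\bk\ne0}F_{Q,\bk}.
$$
Norms and inner products of these functions are taken in $L^2(\R^d)$.

\smallskip
\emph{Small gradients.} On $G$, the difference $F-\widehat\Phi(0)\Psi-F^*$ is $O(\sum_{Q,H}E_{Q,H})$, where
$$
E_{Q,H}(x):=H^{-n}\sum_{\substack{0<|\bk|\lesssim H\\ |\nabla P_\bk(x)|<Q^{-\eps}}}|S_{Q,H}(P_\bk(x))| .
$$
By \eqref{eq generic}, $E_{Q,H}$ vanishes on $G$ unless $H^{m+1}\gtrsim Q^\eps$. Split the sum according to $|\nabla P_\bk(x)|\asymp\Gamma$. There are $O(\log2H)$ dyadic values of $\Gamma$. For each, cover $G$ by a grid of cubes $K$ whose side is a small multiple of $\Gamma/H$.

By Lemma \ref{le tools}(i), $O(H^{m+\eps}\Gamma)$ vectors occur on a given cube. By Lemma \ref{le tools}(iii), each satisfies $\int_K|S_{Q,H}(P_\bk)|^2\lesssim|K|H\Gamma^{-2}\#A_{Q,H}$. So this part of $E_{Q,H}$ has squared $L^2(G)$ norm $O(H^{2m+1+2\eps-n}\mu_{Q,H})$. Hence $\|E_{Q,H}\|_{L^2(G)}\lesssim H^{-1}\mu_{Q,H}^{1/2}$. Summing over $H$ and $Q$ gives
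\begin{equation}\label{eq small gradients}
\|F-\widehat\Phi(0)\Psi-F^*\|_{L^2(G)}\lesssim\Psi^{1/2}.
\end{equation}

\smallskip
\emph{Integration by parts.} Let $Q_1\le Q$ be dyadic, and let $T,\rho,\kappa$ and the cubes $J$ be those attached to $Q$. Let $q\in(Q_1/2,Q_1]$, $q'\in(Q/2,Q]$ and $|\bk|,|\bk'|\lesssim T$. Then
$$
\int\chi_J\,\chi_{Q_1,\bk}\,\chi_{Q,\bk'}\,e(qP_\bk-q'P_{\bk'})=O_N(Q^{-N})\quad\text{for every }N,
$$
unless
\begin{equation}\label{eq stationary}
\big|\nabla P_{\bk'}-(q/q')\nabla P_\bk\big|\le2\kappa\quad\text{throughout }2J.
\end{equation}
Indeed, the left side of \eqref{eq stationary} varies by $O(Q^{-\eps}\kappa)$ on $2J$. Suppose it exceeds $2\kappa$ somewhere, and rescale $2J$ to unit size. The phase then has gradient $\gtrsim Q\kappa\rho=Q^\eps$ and higher derivatives $O(QT\rho^2)=O(1)$, so repeated integration by parts applies. Only polynomially many integrals occur for each $Q$. Those for which \eqref{eq stationary} fails therefore contribute $O(1)$ in total to the sums below.

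\smallskip
\emph{Proportional frequencies.} Expand $\|F^*\|^2$. The linearly dependent pairs $(\bk,\bk')$ contribute
$$
D:=\sum_{\bk}\Big\|\sum_{a\in\Z\setminus\{0\}}\sum_QF_{Q,a\bk}\Big\|^2
\lesssim\sum_{a\ne0}a^2\sum_\bk\Big\|\sum_QF_{Q,a\bk}\Big\|^2,
$$
where $\bk$ runs over primitive vectors up to sign. For equal frequencies and $Q\ge4Q_1$, condition \eqref{eq stationary} fails wherever the amplitude is nonzero, because $q/q'\le1/2$ and the gradient is $\gtrsim Q^{-\eps}$. Therefore
$$
D\lesssim1+\sum_{a\ne0}a^2\sum_Q\sum_\bk\|F_{Q,a\bk}\|^2 .
$$
Restrict to $V/2<|\bk|\le V$ with $V\lesssim T$ dyadic. By Parseval's identity,
$$
\int_0^1|g_{Q,a\bk}(a\theta)|^2\,d\theta\lesssim\sum_{\substack{Q/2<q\le Q\\ \psi(q)|a|V\lesssim1}}\psi(q)^{2n}.
$$
Lemma \ref{le density} applies by \eqref{eq scales}. It bounds the sum of $\|F_{Q,a\bk}\|^2$ over these $\bk$ by $O(V^n)$ times the right side. Summing over $V$ and $Q$ gives $O(|a|^{-n}\Psi)$. Since $\sum a^{2-n}$ converges,
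\begin{equation}\label{eq proportional}
D\lesssim1+\Psi .
\end{equation}

\subsection{An Upper Bound for Independent Frequencies}\label{subsec pairs}
Fix a large dyadic $Q$ and $1\le H,H'\le T$. Consider linearly independent $\bk,\bk'\in\Z^n$ with $|\bk|\lesssim H$ and $|\bk'|\lesssim H'$. Let $Z(\bk,\bk')$ be the set of $x$ such that $\operatorname{dist}(x,G)\lesssim\rho$, both $|\nabla P_\bk(x)|$ and $|\nabla P_{\bk'}(x)|$ are at least $Q^{-\eps}/2$, and
$$
|\nabla P_{\bk'}(x)-t\nabla P_\bk(x)|\le2\kappa\quad\text{for some }0<t\le2 .
$$
What remains of \eqref{eq variance} reduces to the following estimate.

\begin{lemma}\label{le pairs}
For all $S,S'\in L^2(\R/\Z)$,
$$
\sum_{\bk,\bk'}\int_{Z(\bk,\bk')}|S(P_\bk)|\,|S'(P_{\bk'})|
\lessapprox(HH')^{n/2-1/4}\,\|S\|_2\,\|S'\|_2 ,
$$
where the sum is over the pairs just described.
\end{lemma}

We complete the variance bound first and prove the lemma afterwards.

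\begin{proof}[Proof of \eqref{eq variance}]
By \eqref{eq small gradients} and \eqref{eq proportional}, it remains to bound the sum of $\langle F_{Q_1,\bk},F_{Q,\bk'}\rangle$ over linearly independent $\bk,\bk'$. By symmetry we take $Q_1\le Q$. Insert \eqref{eq g}, and fix $(Q_1,H)$ and $(Q,H')$. Write $\mu=\mu_{Q_1,H}$, $\mu'=\mu_{Q,H'}$ and $\nu=\sigma/(10n)$. There are two cases.

Suppose that $HH'\le Q^\nu$. Fix $q,q',\bk,\bk'$ and put $\xi=\bk'-(q/q')\bk$. Since $\bk\wedge\xi=\bk\wedge\bk'$ is integral and nonzero, $|\xi|\gtrsim1/H$. By \eqref{eq sublevel} and \eqref{eq scales}, the cubes satisfying \eqref{eq stationary} have total measure $\lesssim(H\kappa)^\sigma\le Q^{-\sigma/5}$. There are $O((HH')^n)=O(Q^{\sigma/10})$ pairs $(\bk,\bk')$. The contribution is thus $O(\mu\mu'Q^{-\sigma/10})$. For $0<\eta<1$, splitting at $q=1+\Psi$ shows that
\begin{equation}\label{eq weighted sum}
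\sum_q\psi(q)^nq^{-\eta}\lesssim_\eta(1+\Psi)^{1-\eta}.
\end{equation}
So this case contributes $O((1+\Psi)^{2-\sigma/10})$ altogether.

Suppose that $HH'>Q^\nu$. For each pair $(\bk,\bk')$, keep only the cubes $J$ on which \eqref{eq stationary} holds for at least one $(q,q')$. On these cubes, $\chi_J\chi_{Q_1,\bk}\chi_{Q,\bk'}$ is supported in $Z(\bk,\bk')$. Apply Lemma \ref{le pairs} to $S=S_{Q_1,H}$ and $S'=S_{Q,H'}$, for which $\|S\|_2\|S'\|_2=(HH')^{n/2}(\mu\mu')^{1/2}$. The contribution is
$$
\lessapprox(HH')^{-1/4}(\mu\mu')^{1/2}\le Q^{-\nu/4}\Psi .
$$
As $\eps$ is small in terms of $\nu$, this is $O(Q^{-\nu/8}\Psi)$. For each $Q$ there are $O((\log Q)^3)$ choices of $Q_1,H,H'$, so the total is $O(\Psi)$. This proves \eqref{eq variance} with $\eta=\sigma/10$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le pairs}]
Normalize $\|S\|_2=\|S'\|_2=1$, and abbreviate $P=P_\bk$ and $P'=P_{\bk'}$.

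\smallskip
\emph{Step 1: approximating $t$.} Let $x\in Z(\bk,\bk')$, with associated number $t$, and put $\Gamma=|\nabla P(x)|$. By Dirichlet's theorem there are coprime integers $a,b$ with
$$
1\le a\le Q^{2\eps}\Gamma,\qquad |at-b|\le Q^{-2\eps}\Gamma^{-1}.
$$
Since $t\Gamma\asymp|\nabla P'(x)|\gtrsim Q^{-\eps}$, we have $b\asymp at$. In particular $1\le b\lesssim a$. Choose a dyadic $Y\asymp\Gamma/a$, and put $L:=aH'+bH$. Then
\begin{equation}\label{eq sizes}
|\nabla P(x)|\asymp aY\lesssim H,\qquad |\nabla P'(x)|\asymp bY\lesssim H',\qquad Y\gtrsim Q^{-2\eps},
\end{equation}
and consequently
\begin{equation}\label{eq products}
LY\lesssim HH',\qquad Q^{-2\eps}\lesssim abY^2\lesssim HH'.
\end{equation}

The integer vector $\bw:=a\bk'-b\bk$ is nonzero, by linear independence, and $|\bw|\lesssim L$. It satisfies
\begin{equation}\label{eq w}
\nabla P_\bw(x)=(at-b)\nabla P(x)+O(a\kappa).
\end{equation}
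Put $\gamma_0:=Q^{3\eps}T\kappa$, so that $a\kappa\lesssim Q^{-\eps}\gamma_0$. Let $\gamma$ be the least number of the form $2^j\gamma_0$, $j\ge0$, with $|\nabla P_\bw(x)|\le\gamma$. By \eqref{eq w} and \eqref{eq scales}, $\gamma\lesssim1$.

If $\gamma>\gamma_0$, the first term on the right of \eqref{eq w} dominates. Divide by $at-b$ and use $aY\kappa\lesssim T\kappa\le\gamma$. This gives
\begin{equation}\label{eq line}
\nabla P(x)=\Lambda\,\nabla P_\bw(x)+O(a)\quad\text{for some real $\Lambda$ with }|\Lambda|\asymp aY/\gamma .
\end{equation}

\smallskip
\emph{Step 2: counting pairs on a small cube.} Fix $(a,b,Y,\gamma)$, and consider only the triples $(\bk,\bk',x)$ that give rise to these parameters. Take a grid of cubes $K$ of side
$$
s:=Q^{-3\eps}\gamma/(LY).
$$
By \eqref{eq sizes}, \eqref{eq products} and the inequality $L\ge\max(aH',bH)$,
\begin{equation}\label{eq s}
\begin{gathered}
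s\gtrsim\rho,\qquad Ls\lesssim Q^{-\eps}\gamma,\qquad saY\lesssim1,\qquad sbY\lesssim1,\\
Hs\lesssim Q^{-\eps}aY,\qquad H's\lesssim Q^{-\eps}bY .
\end{gathered}
\end{equation}
Let $K$ contain the point $x$ of at least one triple, and choose $x_0\in G$ within $O(s)$ of $K$. For every pair $(\bk,\bk')$ that occurs on $K$, \eqref{eq s} gives
$$
|\nabla P_\bw(x_0)|\lesssim\gamma,\qquad |\nabla P(x_0)|\lesssim aY .
$$
If $\gamma>\gamma_0$, then \eqref{eq line} also holds at $x_0$, because $|\Lambda|Ls+Hs\lesssim a$.

By Lemma \ref{le tools}(i), there are $\lessapprox L^m\gamma$ possibilities for $\bw$. Since $a$ and $b$ are coprime, two pairs with the same $\bw$ differ by $(a\bz,b\bz)$ for some $\bz\in\Z^n$, and
$$
|\bz|\lesssim\min(H/a,H'/b)\asymp HH'/L .
$$
As $HH'/L\gtrsim Q^{-2\eps}$, the normal part of $\bz$ takes $\lessapprox(HH'/L)^m$ values. Group the pairs according to $\bw$ and the normal part of $\bk$. We obtain
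\begin{equation}\label{eq families}
\lessapprox(HH')^m\gamma
\end{equation}
families. Within one family the pairs have the form
$$
\big(\bk_*+a(\bu,0),\ \bk'_*+b(\bu,0)\big),\qquad\bu\in\Z^d,
$$
where $(\bk_*,\bk_*')$ is a fixed member. The vector $\bu$ changes $\nabla P(x_0)$ by $a\bu$, so $|\bu|\lesssim Y$. If $\gamma>\gamma_0$, then \eqref{eq line} confines $\bu$ to within $O(1)$ of a fixed line. In that case the family has $O(1+Y)\lessapprox Y$ members.

\smallskip
\emph{Step 3: the contribution of one family.} By \eqref{eq s}, Lemma \ref{le tools}(iii) applies to both $P$ and $P'$ on $K$.

Suppose first that $\gamma>\gamma_0$. By Cauchy--Schwarz, each member contributes $O(|K|/(sY\sqrt{ab}))$. Since $1/s\lessapprox HH'/\gamma$, the family contributes
\begin{equation}\label{eq family one}
\lessapprox\frac{|K|}{\sqrt{ab}}\cdot\frac{HH'}{\gamma}.
\end{equation}

Now suppose that $\gamma=\gamma_0$. The family may be large, but the values $P(x_0)=P_{\bk_*}(x_0)+a\bu\cdot x_0$ are spread out modulo $1$. By Lemma \ref{le tools}(ii), $\lessapprox1+aY^d\cdot saY$ of them lie within $O(saY)$ of any given point. The first inequality in Lemma \ref{le tools}(iii) now gives
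$$
\sum_\bu\int_K|S(P)|^2\lessapprox\frac{|K|}{a}\Big(\frac1{sY}+a^2Y^d\Big).
$$
The same bound holds for $S'(P')$, with $b$ in place of $a$. We have $b\lesssim a$ and $1/(sY)\lessapprox HH'/\gamma$. By Cauchy--Schwarz, the family contributes
\begin{equation}\label{eq family two}
\lessapprox\frac{|K|}{\sqrt{ab}}\Big(\frac{HH'}{\gamma}+a^2Y^d\Big).
\end{equation}

\smallskip
\emph{Step 4: summation.} Multiply \eqref{eq family one} and \eqref{eq family two} by \eqref{eq families}, and sum over $K$. There are $O((\log Q)^2)$ choices of $Y$ and $\gamma$. By \eqref{eq sizes}, $a\lessapprox H$ and $b\lessapprox H'$. By \eqref{eq products}, $Y\lesssim(HH'/ab)^{1/2}$. The sum in the lemma is therefore
\begin{align*}
&\lessapprox(HH')^{m+1}\sum_{a,b}(ab)^{-1/2}
+\gamma_0\,(HH')^{m+d/2}\sum_{a,b}a^{(3-d)/2}\,b^{-(d+1)/2}\\
&\lessapprox(HH')^{m+3/2}+\gamma_0\,(HH')^{m+d/2},
\end{align*}
where we used $d\ge5$. The first term is at most $(HH')^{n/2-1/2}$. By \eqref{eq scales}, $\gamma_0\lessapprox T^{-m-1/2}\le(HH')^{-m/2-1/4}$. So the second term is $\lessapprox(HH')^{n/2-1/4}$.
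\end{proof}

\subsection{The Curved Case}\label{subsec curved}
We drop the assumption $n\ge2m+4$ and suppose instead that the rank condition of Theorem \ref{thm curved} holds at $\by(x_0)$. Then $n\ge5$. Let $\chi\ge0$ be smooth, supported in a sufficiently small neighborhood of $x_0$, and equal to $1$ on a cube $G$ around $x_0$. For each unit vector $\xi$, either $\nabla P_\xi$ is bounded away from zero on the support of $\chi$, or the Hessian of $P_\xi$ is nonsingular there on a fixed four-dimensional subspace. Stationary phase in those four variables \cite[Chapter VIII]{Ste} gives
\begin{equation}\label{eq decay}
\Big|\int\chi\,e(P_\xi)\Big|\lesssim(1+|\xi|)^{-2}\qquad(\xi\in\R^n).
\end{equation}
We show that \eqref{eq variance} holds for this $G$, with $\eps$ small in terms of $n$. Expand $\int\chi\,|F-\widehat\Phi(0)\Psi|^2$ using \eqref{eq poisson}.

For $\bk\in\Z^n\setminus\{0\}$, the image of $\chi\,dx$ under $P_\bk$ modulo $1$ has absolutely summable Fourier coefficients, by \eqref{eq decay}. Its density is therefore bounded, uniformly in $\bk$. As in the proof of \eqref{eq proportional}, the linearly dependent pairs contribute
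$$
\lesssim\sum_{a\ne0}a^2\sum_{\bk\ne0}\int_0^1|g_{a\bk}|^2
\lesssim\sum_{a\ne0}|a|^{2-n}\,\Psi\lesssim\Psi .
$$

For the independent pairs, fix $q\le q'$ and put $T=(q')^{1/n+\eps}$. Only $|\bk|,|\bk'|\lesssim T$ occur. As before, $|\bk'-(q/q')\bk|\gtrsim1/T$. For each $\bk$, this distance is less than $1$ for only $O(1)$ vectors $\bk'$. By \eqref{eq decay},
$$
\sum_{\bk,\bk'}\Big|\int\chi\,e(qP_\bk-q'P_{\bk'})\Big|
\lesssim(q')^{-2}\,T^n\,(T^2+T^{n-2})\lesssim(q')^{-1/n}.
$$
Multiply by $\psi(q)^n\psi(q')^n$, sum, and use \eqref{eq weighted sum}. This gives \eqref{eq variance} with $\eta=1/n$.

\subsection{Deduction of Theorems \ref{thm main} and \ref{thm curved} from \eqref{eq variance}}
In both settings, countably many sets $\by(G)$ cover almost all of $\cM$. It suffices to prove \eqref{eq main} for almost every $x\in G$.

Let $\psi$ now be arbitrary. Fix $\lambda>1$ and $\delta>0$. Selberg's majorants and minorants of a box (see \cite{BMV}) provide functions $\Phi^\pm$ as in \S\ref{subsec heur} with
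$$
\Phi^-\le\mathbf 1_{(-1,1)^n}\le\Phi^+,\qquad|\widehat{\Phi^\pm}(0)-2^n|<\delta .
$$
Let $\psi^+(q)$ be $\max(\psi(q),q^{-1/n-\eps})$, rounded up to a power of $\lambda$. Let $\psi^-(q)$ be $\psi(q)$ rounded down to a power of $\lambda$, or $0$ if that is less than $q^{-1/n-\eps}$ or if $\psi(q)=0$. The restrictions of $\psi^\pm$ to $q\le X$ are admissible. Denote by $F_X^\pm$ and $\Psi^\pm(X)$ the corresponding sums, formed with $\Phi^\pm$. Then
$$
F_X^-(x)\le R(\by(x),X)\le F_X^+(x),\qquad
\lambda^{-n}\Psi(X)-O(1)\le\Psi^\pm(X)\le\lambda^n\Psi(X)+O(1).
$$

If $\Psi(X)$ is bounded, then \eqref{eq variance} bounds $\int_GR(\by(x),X)\,dx$ uniformly in $X$. By monotone convergence, $R(\by(x),X)$ is bounded in $X$ for almost every $x\in G$.

If $\Psi(X)\to\infty$, let $X_j$ be the least integer with $\Psi(X_j)\ge j^{2/\eta}$. By \eqref{eq variance},
$$
\sum_{j\text{ large}}\int_G\Big|\frac{F^\pm_{X_j}}{\Psi^\pm(X_j)}-\widehat{\Phi^\pm}(0)\Big|^2
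\lesssim\sum_jj^{-2}<\infty .
$$
Hence $F^\pm_{X_j}/\Psi^\pm(X_j)\to\widehat{\Phi^\pm}(0)$ almost everywhere on $G$. The function $R$ is nondecreasing in $X$, and $\Psi(X_{j+1})/\Psi(X_j)\to1$. So for almost every $x\in G$, all limit points of $R(\by(x),X)/\Psi(X)$ lie between $\lambda^{-n}(2^n-\delta)$ and $\lambda^n(2^n+\delta)$. Letting $\lambda\to1$ and $\delta\to0$ along a sequence proves \eqref{eq main}. \qed

\end{document}
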